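\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GE}{\mathrm{G}\beta\mathrm{E}}

\title[Associativity and the threefold way]{Associative additions of random matrices and the threefold way}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random Matrices ; Convolution ; Free Probability ; $\beta$-Ensembles ; Hyperbolic Polynomials ; Jordan Algebras}
\subjclass[2020]{60B20, 46L54, 17C20}

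\begin{document}

\begin{abstract}
Adding a randomly conjugated diagonal matrix to another one defines a random operation on spectra. We determine when this operation is associative. In every size at least $4$, a random unitary matrix gives an associative operation only if it gives the same one as a uniform permutation, orthogonal or unitary matrix. We then replace the determinant by an arbitrary random real-rooted homogeneous polynomial. An associative operation of this kind is determined by one parameter $\beta\in[0,+\infty]$, and it exists in arbitrarily large sizes if and only if $\beta\in\{0,1,2,4,+\infty\}$. Dyson's three values are thus forced by associativity, although no continuous symmetry and no algebra is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $U$ be a random $N\times N$ unitary matrix whose law is unchanged when its rows or its columns are permuted. For $a\in\R^N$, write $D_a$ for the diagonal matrix with entries $a_i$, and denote by $a\star b$ the law of the spectrum of
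\[
D_a+UD_bU^{-1}.
\]
As $N$ grows, this operation approaches the classical convolution if $U$ is a uniform permutation matrix, and the free convolution if $U$ is Haar distributed on the orthogonal or the unitary group. In these three cases it is associative for each $N$, so that one may add several spectra without saying how the sum is bracketed.

Benaych-Georges and L\'evy \cite{BL} joined the permutations to the Haar measure by a Brownian motion on the unitary group. They obtained in the limit a continuum of notions of independence, which are not associative and have no cumulants of order $7$. By the theorems of Speicher \cite{Spe} and Muraki \cite{Mur}, no associative continuum of universal products exists. These theorems say nothing, however, when associativity is required only of the addition of spectra, and in that setting a continuum has since appeared. It is the $\beta$-addition, defined by multiplying multivariate Bessel functions \cite{GM,BCG}. Its high temperature limit \cite{MP,BCG} is an associative interpolation between the classical and free convolutions, which preserves positivity by a recent theorem of Mergny \cite{Mer}. At fixed $N$, the positivity of $\beta$-addition for all $\beta$ is a well-known conjecture (see \cite[Section 1.2]{BCG}). One would like to have matrices behind this continuum, and Edelman \cite{Ede} has proposed that ``ghost'' Haar matrices should make sense for all $\beta>0$.

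Small sizes are encouraging. If $N=2$ and the eigenvalues of the summands have gaps $r$ and $s$, those of the sum have gap $(r^2+s^2+2rs\cos\phi)^{1/2}$, where $\cos\phi=2|U_{11}|^2-1$. When $\phi$ has a density proportional to $\sin^{\beta-1}\phi$, this is the radial addition of Kingman \cite{Kin}, which is associative for every $\beta>0$. If $N=3$, the Fourier matrix, with its rows and columns shuffled, gives the finite free convolution \cite{MSS}, which corresponds to $\beta=+\infty$. Our first main result, Theorem \ref{thm:unitary}, is that this stops there: \emph{for $N\geq4$, the only associative operations obtained from a random unitary matrix are those of the symmetric, orthogonal and unitary groups.} In particular, no continuous path of associative matrix models leads from the permutations to the Haar measure.

One may blame the complex numbers, since this list misses the quaternions. We therefore keep only one feature of the matrix $D_a+UD_bU^{-1}$: its characteristic polynomial is a random homogeneous polynomial in $(z,a,b)$, whose roots in $z$ are real. We call any such random polynomial a \emph{model} (Definition \ref{def:model}). An associative model has a parameter $\beta\in[0,+\infty]$ which determines its operation. Our second main result, Theorem \ref{thm:five}, is that \emph{associative models with parameter $\beta$ exist in arbitrarily large sizes if and only if}
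\[
\beta\in\{0,1,2,4,+\infty\}.
\]
Dyson \cite{Dys} derived the values $1,2,4$ from group symmetry and the classification of real division algebras. Here there is no algebra in the hypotheses, and the proof has to construct one. The theorem also rules out ghost Haar matrices, in any interpretation which gives $D_a+UD_bU^{-1}$ a random real-rooted characteristic polynomial.

The argument examines summands of increasing rank. In Section \ref{sec:one}, summands of rank one produce the parameter $\beta$. In Section \ref{sec:two}, summands of rank two give the expectation of a non-negative determinant, and it turns out to be a positive multiple of $\beta(\beta-1)(\beta-2)\cdots$. In Section \ref{sec:four}, summands of rank $N-4$ lead, as $N\to\infty$, to a Euclidean Jordan algebra of rank $4$ and dimension $4+6\beta$. The table gathers the conclusions.

\begin{table}[h]
\begin{tabular}{|c|c|c|}
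\hline
$\beta$ & Associative model & Sizes\\
\hline
$0$ & Permutation matrices & All\\
\hline
$1,\ 2,\ 4$ & Haar measure on $O(N)$, $U(N)$, $Sp(N)$ & All\\
\hline
$+\infty$ & Finite free convolution & All\\
\hline
Not an integer & \textbf{None} & $N>\beta+2$\\
\hline
Any other integer & \textbf{None} & $N$ large enough\\
\hline
\end{tabular}
\end{table}

Several ideas come from elsewhere. Rank one perturbations with Gamma weights were used by Anderson \cite{And} and by Forrester and Rains \cite{FR}. The set of parameters found in Section \ref{sec:two} is Gindikin's set for Wishart laws \cite{Gin}, and detecting it by the sign of an expected determinant is in the spirit of Shanbhag \cite{Sha}. The new point there is that the law of the spectrum determines that expectation. The equality case studied in Section \ref{sec:four} is a relative of Cartan's theorem on isoparametric cubics \cite{Car} and of the isometric hyperbolic polynomials of \cite{BGLS}.

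\section{Preliminaries}

Throughout, $|\cdot|$ is the Euclidean norm, $\one=(1,\ldots,1)$, the canonical basis is $(\delta_i)$ and $\delta=\delta_1$. The elementary symmetric polynomials are denoted by $e_j$ and the power sums by $p_j$.

\subsection{Characteristic polynomials}

\begin{definition}
Let $V$ be a finite-dimensional real vector space. A \emph{characteristic polynomial of degree $N$} on $V$ is a real homogeneous polynomial $\chi(z;v)$ of degree $N$ on $\R\times V$, in which $z^N$ has coefficient $1$, and such that $\chi(\,\cdot\,;v)$ has only real roots for every $v\in V$. These roots $\la_1(v)\geq\cdots\geq\la_N(v)$ are the \emph{eigenvalues} of $v$.
\end{definition}

These are hyperbolic polynomials in the sense of G\aa rding. In general they are not determinants, but they are so on every plane.

\begin{theorem}[\cite{HV,LPR}]\label{thm:lax}
Let $\chi$ be a characteristic polynomial of degree $N$ on $V$, and let $v,w\in V$. There exist real symmetric $N\times N$ matrices $A,B$ such that $\chi(z;sv+tw)=\det(z-sA-tB)$ for all $z,s,t$.
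\end{theorem}

The following properties of symmetric matrices therefore hold for any characteristic polynomial.
\begin{itemize}
\item[(H1)] Each sum $\la_1+\cdots+\la_j$ is convex and positively homogeneous. One has $|\la(v)-\la(w)|\leq|\la(v-w)|$. If $w$ has non-negative eigenvalues, then $\la_j(v+w)\geq\la_j(v)$ for all $j$.
\item[(H2)] If $w$ has at most one non-zero eigenvalue, then $\chi(z;v+tw)$ is affine in $t$. If $\la(w)=\one$, then $\chi(z;v+tw)=\chi(z-t;v)$.
\end{itemize}

\subsection{Models}

\begin{definition}[Model]\label{def:model}
A \emph{model of size $N\geq2$} is a random characteristic polynomial $\chi(z;a,b)$ of degree $N$ on $\R^N\times\R^N$ such that
\[
\chi(z;a,0)=\prod_i(z-a_i),\qquad \chi(z;0,b)=\prod_i(z-b_i),
\]
and whose law is invariant under the permutations of the $a_i$ and under those of the $b_i$. We denote by $a\star b$ the law of $\la(a,b)$, and we extend $\star$ bilinearly to probability measures. The model is \emph{associative} if $(a\star b)\star c=a\star(b\star c)$ for all $a,b,c\in\R^N$.
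\end{definition}

The law $a\star b$ does not depend on the order of the entries of $a$ or of $b$. Since $|\la(a,b)|\leq|a|+|b|$, the coefficients of $\chi$ are bounded random variables.

If $U$ is as in the introduction, then $\det(z-D_a-UD_bU^{-1})$ is a model, which we call a \emph{unitary model}. \emph{Quaternionic models} are defined in the same way with the Moore determinant. The Haar measures on the symmetric group, $O(N)$, $U(N)$ and $Sp(N)$ give associative models, because $\star$ then describes the sum of independent conjugation-invariant matrices. The expectation of any of these four polynomials is a deterministic associative model, the finite free convolution \cite{MSS}.

\subsection{Summands of rank at most two}
By (H2), a model is a polynomial in the variables $z-a_i$ and $b_j$ which is affine in each of them. It is homogeneous of degree $N$. Hence there are random vectors $x,y\in\R^N$ and a random symmetric matrix $X$ with zero diagonal, which do not depend on $z,a,b$, such that
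\begin{equation}\label{eq:ranktwo}
\chi\big(z;a,(b_1,b_2,0,\ldots,0)\big)=F_a(z;\,b_1x+b_2y,\,b_1b_2X)\prod_i(z-a_i),
\end{equation}
where
\[
F_a(z;t,Y)=1-\sum_i\frac{t_i}{z-a_i}+\sum_{i<j}\frac{Y_{ij}}{(z-a_i)(z-a_j)}.
\]
The law of $(x,y,X)$ is invariant under permutations of the indices.

\begin{lemma}\label{lem:coef}
1. The $x_i$ are non-negative and their sum is $1$.\\
2. The quadratic form $h\mapsto 2(x\cdot h)(y\cdot h)-h^TXh$ is non-negative on $\R^N$.\\
3. Its rank is at most $2$ for a unitary model and at most $4$ for a quaternionic one.
\end{lemma}

\begin{proof}
1. Choose $a$ with distinct entries and apply Theorem \ref{thm:lax} to $(a,0)$ and $(0,\delta)$. We may take $A=D_a$. Then $B=ww^T$ for a unit vector $w$, and $x_i=w_i^2$.

2. We may assume that no $h_i$ is zero. Set $a_i=1/h_i$, and let $b=(b_1,b_2,0,\ldots,0)$ with $b_1,b_2$ in the upper half-plane. By Theorem \ref{thm:lax} applied to $(a,\operatorname{Re}b)$ and $(0,\operatorname{Im}b)$, we have $\chi(-i\eps;a,b)=\pm\det(A+i(B+\eps))$ with $B\geq0$. This is non-zero for $\eps>0$. By Hurwitz's theorem, the polynomial
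\[
\frac{\chi(0;a,b)}{\chi(0;a,0)}=1+b_1\,x\cdot h+b_2\,y\cdot h+\tfrac12b_1b_2\,h^TXh
\]
has no zero with both $b_1$ and $b_2$ in the upper half-plane. Solving for $b_2$ gives a real homography in $b_1$ with determinant $\frac12h^TXh-(x\cdot h)(y\cdot h)$. This determinant therefore cannot be positive.

3. The principal minors of $UD_bU^{-1}$ give $x_i=|U_{i1}|^2$, $y_i=|U_{i2}|^2$ and $X_{ij}=x_iy_j+x_jy_i-2\operatorname{Re}(\overline{w_i}w_j)$, where $w_i=\overline{U_{i1}}U_{i2}$. The form is thus $2|\sum_ih_iw_i|^2$.
\end{proof}

We write $\Phi_{s,x}(a)$ for the roots of
\begin{equation}\label{eq:rankone}
\prod_i(z-a_i)-s\sum_ix_i\prod_{l\neq i}(z-a_l).
\end{equation}
By \eqref{eq:ranktwo}, $a\star s\delta$ is the law of $\Phi_{s,x}(a)$. Exchanging the roles of $a$ and $b$, we see that $s\delta\star a$ is the law of $\Phi_{s,x'}(a)$, for another exchangeable random point $x'$ of the simplex.

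\section{A continuum of candidates}\label{sec:one}

For $0<\theta<+\infty$, let $\mathrm{Dir}(\theta)$ be the law of $\gamma/(\gamma_1+\cdots+\gamma_N)$, where the $\gamma_i$ are independent Gamma variables of shape $\theta$. Let $\mathrm{Dir}(0)$ be the uniform law on $\{\delta_1,\ldots,\delta_N\}$, and $\mathrm{Dir}(+\infty)$ the Dirac mass at $\one/N$.

\begin{theorem}\label{thm:beta}
In an associative model, $x$ has the law $\mathrm{Dir}(\beta/2)$ for a unique $\beta\in[0,+\infty]$, which we call the \emph{parameter} of the model. Two associative models with the same size and the same parameter define the same operation.
\end{theorem}

The five associative models listed above have parameters $0,1,2,4$ and $+\infty$. For the second assertion we shall need a lemma. If $g$ is a symmetric polynomial on $\R^N$, set $T_sg(a)=\E\,g(\Phi_{s,x}(a))$. This is a polynomial in $s$ and $a$, symmetric in $a$.

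\begin{lemma}\label{lem:span}
If $T_{s_1}\cdots T_{s_m}g(0)=0$ for all $m\geq0$ and all $s_1,\ldots,s_m\in\R$, then $g=0$.
\end{lemma}

\begin{proof}
These polynomials $g$ form a vector space $\mathcal N$, which is stable under every $T_s$ and contains no non-zero constant. Suppose that $g\in\mathcal N$ is non-zero and of minimal degree. Write $g=G(e_1,\ldots,e_N)$. Let $d\geq1$ be the degree of $G$, and $G_d$ its homogeneous part of degree $d$. By \eqref{eq:rankone},
\[
e_j(\Phi_{s,x}(a))=e_j(a)+s\,\ell_{j-1},\qquad \ell_j=\sum_{|J|=j}\Big(\sum_{i\notin J}x_i\Big)\prod_{i\in J}a_i .
\]
The coefficient of $s^d$ in $T_sg$ is thus $\E\,G_d(1,\ell_1,\ldots,\ell_{N-1})$. It belongs to $\mathcal N$ and has a smaller degree than $g$, so it is zero.

Now the leading monomial of $\E\prod_{j=1}^{N-1}\ell_j^{n_j}$ for the lexicographic order is $\prod_j(a_1\cdots a_j)^{n_j}$, since its coefficient is at least $\E\,x_N^{n_1+\cdots+n_{N-1}}>0$. These monomials are pairwise distinct. Hence $G_d(1,\cdot\,,\ldots,\cdot)=0$, so that $G_d=0$, a contradiction.
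\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:beta}]
Take $x$ and $x'$ independent, fix $a_1>\cdots>a_N$ and label all roots in decreasing order. For small $s$, they are analytic in $(s,a,x)$, and
\[
\Phi_{s,x}(a)_i=a_i+sx_i+s^2\sum_{j\neq i}\frac{x_ix_j}{a_i-a_j}+O(s^3).
\]
Let $\alpha\in\R$. The vectors $c=\Phi_{\eps,x}(\Phi_{\alpha\eps,x'}(a))$ and $c'=\Phi_{\alpha\eps,x'}(\Phi_{\eps,x}(a))$ have laws $(\alpha\eps\delta\star a)\star\eps\delta$ and $\alpha\eps\delta\star(a\star\eps\delta)$, which coincide. Both are equal to $a+\eps(x+\alpha x')+O(\eps^2)$, and
\[
c'_i-c_i=\alpha\eps^3\sum_{j\neq i}\frac{K_{ij}}{(a_i-a_j)^2}+O(\eps^4),\qquad K_{ij}=x_ix_j(x'_i-x'_j)-\alpha x'_ix'_j(x_i-x_j).
\]
For $\xi\in\R^N$, we compare the expectations of $e^{\xi\cdot(c-a)/\eps}$ and $e^{\xi\cdot(c'-a)/\eps}$ at order $\eps^2$, and find
\[
\alpha\sum_{i<j}\frac{\xi_i-\xi_j}{(a_i-a_j)^2}\,\E\big[e^{\xi\cdot(x+\alpha x')}K_{ij}\big]=0.
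\]
The functions $(a_i-a_j)^{-2}$ are linearly independent, so each of these expectations vanishes for all $\xi$ and $\alpha$. Differentiating at $\alpha=0$ and using the exchangeability of $x'$, we get
\begin{equation}\label{eq:epd}
A(\xi_i-\xi_j)\,\E[e^{\xi\cdot x}x_ix_j]=B\,\E[e^{\xi\cdot x}(x_i-x_j)],
\end{equation}
where $A=\frac12\E(x'_1-x'_2)^2$ and $B=\E\,x'_1x'_2$ are non-negative and not both zero.

For a multi-index $\nu$ of total degree $k$, set $m_\nu=\E\,x^\nu$. The coefficient of $\xi^\nu$ in \eqref{eq:epd} gives $(A\nu_i+B)m_{\nu+\delta_j}=(A\nu_j+B)m_{\nu+\delta_i}$. Summing over $j$, we obtain
\[
(Ak+NB)\,m_{\nu+\delta_i}=(A\nu_i+B)\,m_\nu .
\]
Together with $m_{\delta_i}=1/N$, this is P\'olya's recursion for the moments of $\mathrm{Dir}(B/A)$. The first assertion follows.

Let $f$ be a symmetric polynomial and fix $a\in\R^N$. Then $g(b)=\int f\,d(a\star b)$ is a symmetric polynomial in $b$. Associativity, applied to $a\star s_1\delta\star\cdots\star s_m\delta$, gives
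\[
T_{s_1}\cdots T_{s_m}g(0)=T_{s_1}\cdots T_{s_m}f(a).
\]
The operators $T_s$ depend only on $N$ and $\beta$. By Lemma \ref{lem:span}, the same is true of $g$, and hence of the compactly supported measure $a\star b$.
\end{proof}

\section{Computation rules in rank two}\label{sec:two}

\subsection{Main results}

\begin{theorem}\label{thm:wallach}
The parameter of an associative model of size $N$ belongs to $\{0,1,\ldots,N-3\}\cup[N-2,+\infty]$.
\end{theorem}

\begin{theorem}\label{thm:unitary}
A unitary model of size $N\geq4$ is associative if and only if it defines the same operation as the Haar measure on the symmetric group, on $O(N)$ or on $U(N)$.
\end{theorem}

Both theorems follow from one computation. Let $2\leq n\leq N$. For $t\in\R^N$ and a symmetric $N\times N$ matrix $Y$, denote by $t_{[n]}$ and $Y_{[n]}$ their restrictions to the first $n$ indices, and set
\[
\Omega_n(t,Y)=(-1)^n\det\begin{pmatrix}0&t_{[n]}^T\\ t_{[n]}&Y_{[n]}\end{pmatrix}.
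\]
This polynomial has degree $2$ in $t$ and $n-1$ in $Y$. If $t_{[n]}\neq0$, let $O$ be an $N\times(n-1)$ matrix whose columns are an orthonormal basis of the orthogonal complement of $t_{[n]}$ in $\R^n\subset\R^N$. An orthogonal change of basis shows that
\begin{equation}\label{eq:border}
\Omega_n(t,Y)=|t_{[n]}|^2\det(-O^TYO).
\end{equation}
By Lemma \ref{lem:coef}, we have $\Omega_n(x,X)\geq0$ in every model. Moreover $\Omega_4(x,X)=0$ in a unitary model and $\Omega_6(x,X)=0$ in a quaternionic one.

\begin{proposition}\label{prop:volume}
In an associative model with parameter $\beta\in(0,+\infty)$, one has, for $2\leq n\leq N$ and some constant $C=C(n,N,\beta)>0$,
\[
\E\,\Omega_n(x,X)=C\,\beta(\beta-1)\cdots(\beta-n+2).
\]
\end{proposition}

\subsection{The moments which the spectrum determines}
For a given $a$, the spectrum depends on $(t,Y)$ only through the $N$ residues of $F_a(\,\cdot\,;t,Y)$. The next lemma shows that, as $a$ varies, this is enough to recover the expectation of $\Omega_n$.

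\begin{lemma}\label{lem:access}
Let $\Lambda$ be a linear form on the polynomials in the variables $t_i$ and $Y_{ij}=Y_{ji}$, $i\neq j$, and set $Y_{ii}=0$. Assume that $\Lambda$ is invariant under permutations of the indices, and that it vanishes on all products $\prod_{l=1}^mF_a(z_l;t,Y)$ with $m\geq0$, $a\in\R^N$ and $z_l\in\R\setminus\{a_1,\ldots,a_N\}$. Then $\Lambda(\Omega_n)=0$.
\end{lemma}

\begin{proof}
Let $I_1,\ldots,I_r$ be a partition of $\{1,\ldots,n\}$ and let $h_1,\ldots,h_n$ be non-zero reals. Choose $z_l=lR$, $a_i=lR-1/h_i$ for $i\in I_l$, and $a_i=-R$ for $i>n$. As $R\to+\infty$,
\[
F_a(z_l;t,Y)-1\longrightarrow E_l:=-\sum_{i\in I_l}h_it_i+\sum_{i,j\in I_l,\ i<j}h_ih_jY_{ij}.
\]
Hence $\Lambda$ vanishes on every product $\prod_lE_l^{m_l}$, and therefore on the coefficient of $h_1^2\cdots h_n^2$ in such a product.

Call a monomial \emph{admissible} if each of the indices $1,\ldots,n$ occurs exactly twice in it, no other index occurs, and exactly two of its factors are variables $t_i$. All the monomials of $\Omega_n$ are admissible. Draw an edge between $i$ and $j$ for each factor $Y_{ij}$. One component of this multigraph is a path, possibly reduced to a point, whose ends carry the two variables $t_i$. The other components are cycles, possibly of length $2$.

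Let $M$ be an admissible monomial with components $I_1,\ldots,I_r$, the path being $I_1$. Take $m_1=|I_1|+1$ and $m_l=|I_l|$ for $l\geq2$. Counting degrees in $h$, we see that the terms contributing to the coefficient of $h_1^2\cdots h_n^2$ in $\prod_lE_l^{m_l}$ take two variables $t_i$ from $E_1^{m_1}$ and none from the other factors. This coefficient is thus a combination with positive coefficients of admissible monomials, one of which is $M$.

Each of these monomials either has more than $r$ components, or consists of a path on $I_1$ and a cycle on each other $I_l$. In the second case it is the image of $M$ by a permutation. A descending induction on $r$ now gives $\Lambda(M)=0$.
\end{proof}

\subsection{Comparison with a formal Wishart matrix}
When $\beta$ is a positive integer, let $W=\frac12\sum_{k=1}^\beta g_kg_k^T$, where the $g_k$ are independent standard Gaussian vectors of $\R^N$. Since $\E\,e^{\Tr SW}=\det(1-S)^{-\beta/2}$ for small symmetric $S$, the moments of $W$ are polynomials in $\beta$. They define, for every real $\beta>0$, a linear form $\W_\beta$ on the polynomials in the entries of a symmetric matrix $W$. It need not be positive. The following properties hold for integers, hence for all $\beta$.
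\begin{itemize}
\item[(W1)] The form $\W_\beta$ is invariant under orthogonal conjugation, and it gives the diagonal entries of $W$ the joint moments of independent Gamma variables of shape $\beta/2$.
\item[(W2)] For any $N\times m$ matrix $P$, one has
\[
\W_\beta\det(2P^TWP)=\beta(\beta-1)\cdots(\beta-m+1)\det(P^TP).
\]
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:volume}]
Let $\rho,\rho'$ be independent Gamma variables of shape $N\beta/2$, and let $\eps>0$. Let $c$ have the law $a\star\rho\delta\star\eps\rho'\delta$, averaged over $\rho$ and $\rho'$. We describe the random function $R(z)=\prod_i(z-c_i)/(z-a_i)$ in two ways.

$\bullet$ Let us add the last two terms first. By \eqref{eq:rankone}, the result is $(b_1,b_2,0,\ldots,0)$ with $b_1\geq b_2\geq0$ and
\[
b_1+b_2=\rho+\eps\rho',\qquad b_1b_2=\eps\rho\rho'\eta,
\]
where $\eta$ is an independent copy of $1-x_1$. By \eqref{eq:ranktwo}, $R$ has the law of $F_a(\,\cdot\,;b_1x+b_2y,b_1b_2X)$, with $(b_1,b_2)$ independent of $(x,y,X)$.

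$\bullet$ Let us add from left to right. By Theorem \ref{thm:beta}, the entries of $\gamma=\rho x$ are independent Gamma variables of shape $\beta/2$. The first addition gives the spectrum $a'$ of $A'=D_a+ww^T$, where $w_i=\sqrt{\gamma_i}$. The second one multiplies the characteristic polynomial by $1-\eps\sum_j\gamma'_j/(z-a'_j)$, where $\gamma'$ is an independent copy of $\gamma$.

By (W1), this factor has the same joint moments at non-real points $z$, given $\gamma$, as $1-\eps\Tr\big(W(z-A')^{-1}\big)$ has under $\W_\beta$. Let $d$ be the diagonal of $W$. Expanding $\det(z-D_a-ww^T-\eps W)$ in principal minors, to first order in $\eps$, we find
\[
\frac{\det(z-A')}{\det(z-D_a)}\Big(1-\eps\Tr\big(W(z-A')^{-1}\big)\Big)=F_a(z;\gamma+\eps d,\eps\widetilde X),
\]
where the matrix $\widetilde X=\gamma d^T+d\gamma^T-2D_wWD_w$ has zero diagonal.

By associativity, the linear form
\[
\Lambda(f)=\E\,f(b_1x+b_2y,\,b_1b_2X)-\E\,\W_\beta f(\gamma+\eps d,\,\eps\widetilde X)
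\]
vanishes on the products $\prod_lF_a(z_l;t,Y)$ for non-real $z_l$, and so for all $z_l$ at which they are defined. It is invariant under permutations. By Lemma \ref{lem:access}, $\Lambda(\Omega_n)=0$. We divide this equality by $\eps^{n-1}$ and let $\eps$ tend to $0$. Since $b_1\to\rho$ and $b_2\to0$, dominated convergence gives
\[
\E\big[\rho^2(\rho\rho'\eta)^{n-1}\big]\;\E\,\Omega_n(x,X)=\E\,\W_\beta\,\Omega_n(\gamma,\widetilde X).
\]
Finally, \eqref{eq:border} gives $\Omega_n(\gamma,\widetilde X)=|\gamma_{[n]}|^2\det(2P^TWP)$, where $P=D_wO$ has rank $n-1$. We conclude with (W2).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:wallach} and \ref{thm:unitary}]
Suppose that $j<\beta<j+1$ for an integer $j$ with $0\leq j\leq N-3$. Proposition \ref{prop:volume} with $n=j+3$ gives a negative expectation to the non-negative variable $\Omega_n(x,X)$. This proves Theorem \ref{thm:wallach}.

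Consider now an associative unitary model of size $N\geq4$, so that $\Omega_4(x,X)=0$. If $\beta=+\infty$, then by Theorem \ref{thm:beta} the polynomial $\chi$ is almost surely that of the finite free convolution. In that case $x_i=1/N$ and $X_{ij}=2/(N(N-1))$ for $i\neq j$, and \eqref{eq:border} shows that $\Omega_n(x,X)>0$ for all $n$. Hence $\beta$ is finite, and Proposition \ref{prop:volume} with $n=4$ leaves only $\beta\in\{0,1,2\}$. Theorem \ref{thm:beta} then identifies the operation. The converse was noted after Definition \ref{def:model}.
\end{proof}

\section{The lack of ghosts}\label{sec:four}

Theorem \ref{thm:wallach} allows every integer value of the parameter. In this section we exclude all but the classical ones.

\begin{theorem}\label{thm:five}
Let $\beta\in[0,+\infty]$. There exist associative models with parameter $\beta$ and of arbitrarily large size if and only if $\beta\in\{0,1,2,4,+\infty\}$.
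\end{theorem}

\begin{corollary}
1. For every $B<+\infty$ there is $N_0$ such that any associative model of size $N\geq N_0$ and parameter at most $B$ defines the same operation as the Haar measure on the symmetric group, $O(N)$, $U(N)$ or $Sp(N)$.\\
2. The same conclusion holds for all associative quaternionic models of large enough size.
\end{corollary}

\begin{proof}
For $N>B+2$, Theorem \ref{thm:wallach} leaves finitely many values in $[0,B]$, and Theorems \ref{thm:five} and \ref{thm:beta} apply to each of them. In a quaternionic model of size at least $6$ we have $\Omega_6(x,X)=0$, which gives $\beta\leq4$ as in the proof of Theorem \ref{thm:unitary}.
\end{proof}

We already know models for the five values. From now on we fix $\beta=2\theta\in(0,+\infty)$, and we assume that an associative model with parameter $\beta$ is given for each $N$ in an infinite set of integers larger than $4$. By Theorem \ref{thm:wallach}, $\beta$ is an integer. We set
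\[
n=3+6\beta,\qquad \sigma^2=\tfrac14+\theta=\tfrac n{12}.
\]

\subsection{Corners}
The \emph{corner} of $a\in\R^m$ is the random vector $a'\in\R^{m-1}$ of the roots of $\sum_i\gamma_i\prod_{l\neq i}(z-a_l)$, where the $\gamma_i$ are independent Gamma variables of shape $\theta$. Its law is the Dixon--Anderson distribution \cite{And}. Let $\GE_m$ be the law on $\R^m$ with density proportional to $e^{-|a|^2/2}\prod_{i<j}|a_i-a_j|^\beta$. We shall use two classical facts, in which vectors are considered up to the order of their entries.
\begin{itemize}
\item[(C1)] If $a$ has law $\GE_m$, then $a'$ has law $\GE_{m-1}$ \cite[Chapter 4]{For}.
\item[(C2)] Let $P_\mu$ be the Jack symmetric function of parameter $1/\theta$. If the partition $\mu$ has at most $m-1$ parts, then \cite[Section 6]{OO}
\[
\E\,\frac{P_\mu(a')}{P_\mu(1^{m-1})}=\frac{P_\mu(a)}{P_\mu(1^m)}.
\]
Moreover, $P_\mu(1^m)$ is a polynomial in $m$ whose degree is that of $P_\mu$ \cite{Sta}.
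\end{itemize}

Let $q(z;a)$ be $(-1)^{N}$ times the coefficient of the monomial $b_1\cdots b_{N-4}$ in $\chi(z;a,b)$. In a unitary model, it is the characteristic polynomial of a $4\times4$ principal submatrix of $U^{-1}D_aU$.

\begin{lemma}\label{lem:corner}
The polynomial $q$ is a characteristic polynomial of degree $4$ on $\R^N$, affine in each $a_i$. For every $a$, its roots have the law of the vector obtained from $a$ by taking $N-4$ successive corners.
\end{lemma}

\begin{proof}
Apply to $a$ the maps $\Phi_{R,x}$ for $N-4$ independent copies of $x$, and let $R\to+\infty$. Suppose that, before one of these steps, $m$ eigenvalues converge to $u_1,\ldots,u_m$ and the others tend to $+\infty$. Up to a normalizing factor, the polynomial \eqref{eq:rankone} converges to $\sum_{i\leq m}x_i\prod_{l\leq m,\,l\neq i}(z-u_l)$. After the step, $m-1$ eigenvalues therefore converge to a corner of $u$, and the others tend to $+\infty$. In the end, four eigenvalues converge to the iterated corner of $a$.

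By associativity, the same spectrum has the law $a\star Rb$, averaged over $b$ distributed as $\delta\star\cdots\star\delta$ with $N-4$ factors. The case $a=0$ shows that $b=(b_1,\ldots,b_{N-4},0,0,0,0)$ with positive $b_j$. It remains to observe that $\chi(z;a,Rb)/\prod_{j\leq N-4}(-Rb_j)$ converges to $q(z;a)$, and that $q(z;0)=z^4$.
\end{proof}

Let $g$ be a standard Gaussian vector of $\R^N$, independent of the model. The next lemma is a form of the known central limit theorem for corners (see \cite{AN}).

\begin{lemma}\label{lem:clt}
As $N\to\infty$, the roots of $q(\,\cdot\,;\sqrt{\theta N}g)$ converge, in law and with all their moments, to $\kappa+\sqrt\theta\,\zeta\one$. Here $\kappa$ has law $\GE_4$ and $\zeta$ is an independent standard Gaussian variable.
\end{lemma}

\begin{proof}
Let $\mu$ have at most four parts. By (C2), the expectation of $P_\mu$ at the iterated corner of $a\in\R^N$ is $P_\mu(1^4)P_\mu(a)/P_\mu(1^N)$. This is a fixed polynomial in the quantities $p_j(a)/N^j$, multiplied by a convergent numerical sequence.

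Take first $a=\sqrt{\theta N}g$, and then $a=\kappa_N+\sqrt\theta\,\zeta\one$ with $\kappa_N$ of law $\GE_N$. In both cases,
\[
\big(p_1(a)/N,\ p_2(a)/N^2,\ \max_i|a_i|/N\big)\longrightarrow(\sqrt\theta\,\zeta,\ \theta,\ 0)
\]
in law, and all moments remain bounded. In the second case this holds because $p_1(\kappa_N)$ is centered Gaussian with variance $N$, $p_2(\kappa_N)$ is a chi-square variable with $N+\theta N(N-1)$ degrees of freedom, and $\E\,p_4(\kappa_N)=O(N^3)$.

Thus $p_j(a)/N^j\to0$ for $j\geq3$, and the two choices lead to the same limit. By (C1), the iterated corner in the second case is exactly $\kappa+\sqrt\theta\,\zeta\one$. The $P_\mu$ span the symmetric polynomials in four variables, and the limiting law is determined by its moments.
\end{proof}

The mean of the four limiting roots is centered Gaussian with variance $\sigma^2$. It is independent of their projection $\kappa^\circ$ on the hyperplane $H=\one^\perp\subset\R^4$. The vector $\kappa^\circ$ has a density proportional to $e^{-|\la|^2/2}\prod_{i<j}|\la_i-\la_j|^\beta$ on $H$, so that $|\kappa^\circ|^2$ is a chi-square variable with $n$ degrees of freedom.

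\subsection{A limit in finite dimension}
Although $q$ has $N$ variables, we now show that only a bounded number of directions matter.

\begin{proposition}\label{prop:limit}
There is a random characteristic polynomial $\psi$ of degree $4$ on $\R^n$ with the following properties.\\
1. For all $v\in\R^n$, one has $\la(v)\in H$ and $|\la(v)|=|v|$.\\
2. One has $\Delta_v\psi=-\sigma^2\partial_z^2\psi$.\\
3. If $v$ is a standard Gaussian vector independent of $\psi$, then $\la(v)$ has the law of $\kappa^\circ$.
\end{proposition}

\begin{proof}
For $v\in\R^N$, the mean of the roots of $q(\,\cdot\,;\sqrt{\theta N}v)$ is a random linear form $m\cdot v$. Set $\psi_N(z;v)=q(z+m\cdot v;\sqrt{\theta N}v)$. The roots of $\psi_N$ have sum zero, and the sum of their squares is a non-negative quadratic form $Q(v)=v^TGv$.

Since $q$ is affine in each variable, $\psi_N(z-m\cdot v;v)$ is harmonic in $v$. In other words,
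\begin{equation}\label{eq:harmonic}
\Delta_v\psi_N-2\,m\cdot\nabla_v\partial_z\psi_N+|m|^2\partial_z^2\psi_N=0.
\end{equation}
As $\psi_N=z^4-\frac12Qz^2+\cdots$, the coefficient of $z^2$ in \eqref{eq:harmonic} gives $\Tr G=12|m|^2$.

We now apply Lemma \ref{lem:clt}, integrating first with respect to $g$. The even moments of $m\cdot g$ give $\E|m|^{2j}\to\sigma^{2j}$ for all $j$. Hence $|m|^2\to\sigma^2$ and $\Tr G\to n$ in every $L^r$ with $r<\infty$. Next,
\begin{align*}
\E\,Q(g)^2&=\E\big[(\Tr G)^2+2\Tr G^2\big]\longrightarrow n^2+2n,\\
\E\,Q(g)^3&=\E\big[(\Tr G)^3+6\Tr G\,\Tr G^2+8\Tr G^3\big]\longrightarrow n^3+6n^2+8n,\\
\E\,(m\cdot g)^2Q(g)&=\E\big[|m|^2\Tr G+2Q(m)\big]\longrightarrow\sigma^2n.
\end{align*}
Since $0\leq\Tr G^2\leq(\Tr G)^2$, we deduce in turn that $\E\Tr G^2\to n$, $\E\Tr G^3\to n$ and $\E\,Q(m)\to0$. In particular,
\[
\E\Tr\big(G(1-G)^2\big)\longrightarrow0 .
\]
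It follows that, in probability, the $n$ largest eigenvalues of $G$ tend to $1$ and the sum $\tau_N$ of the others tends to $0$.

Choose measurably an orthonormal basis of eigenvectors of $G$, by decreasing eigenvalues. Identify the span of the first $n$ vectors with $\R^n$, and let $\pi$ be the orthogonal projection on it. The coefficient of $z^{4-j}$ in $\psi_N$ is a form of degree $j$ which is bounded by a constant times $Q^{j/2}$. By the polarization identity, the associated symmetric $j$-linear form is bounded at $(v_1,\ldots,v_j)$ by
\begin{equation}\label{eq:polar}
K\,Q(v_1)^{1/2}\cdots Q(v_j)^{1/2},
\end{equation}
where $K$ is an absolute constant. The restrictions of the $\psi_N$ to $\R^n$ therefore form a tight sequence. Let $\psi$ be the limit in law of a subsequence. It is a characteristic polynomial, and it satisfies the first assertion.

Let us evaluate \eqref{eq:harmonic} at a fixed point of $\R\times\R^n$. By \eqref{eq:polar}, the last $N-n$ basis vectors contribute at most a tight multiple of $\tau_N$ to the Laplacian, and the middle term is at most a tight multiple of $Q(m)^{1/2}$. This gives the second assertion.

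Finally, the conditional expectation of $Q(g-\pi g)$ given the model is $\tau_N$. By \eqref{eq:polar} again, $\psi_N(\,\cdot\,;g)-\psi_N(\,\cdot\,;\pi g)\to0$ in probability. Since $\pi g$ is a standard Gaussian vector of $\R^n$ independent of the model, the third assertion follows from Lemma \ref{lem:clt}.
\end{proof}

By (H1) and the first assertion, the map $\la:\R^n\to H$ is $1$-Lipschitz. The other two assertions force it to be as far as possible from contracting.

\begin{lemma}\label{lem:submersion}
Almost surely, for almost every $v\in\R^n$, the eigenvalues of $v$ are distinct and the differential $J:\R^n\to H$ of $\la$ at $v$ satisfies $JJ^T=\mathrm{Id}_H$.
\end{lemma}

\begin{proof}
Let $v$ be Gaussian as in Proposition \ref{prop:limit}. Its eigenvalues are almost surely distinct, so $J$ is well defined, and $\|J\|\leq1$. On $H$, consider the operator
\[
L=\Delta_H+\beta\sum_{i<j}\frac{\partial_i-\partial_j}{\la_i-\la_j},\qquad \Delta_H=\sum_i\partial_i^2-\frac14\Big(\sum_i\partial_i\Big)^2.
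\]
A direct computation gives $L\prod_i(z-\la_i)=-(\frac14+\frac\beta2)\,\partial_z^2\prod_i(z-\la_i)$. Comparing with the second assertion of Proposition \ref{prop:limit}, we obtain
\[
\Delta(e_j\circ\la)=(Le_j)\circ\la,\qquad j=2,3,4.
\]
Let $\nabla e_j$ denote the gradient in $H$. We integrate by parts, first against the Gaussian measure of $\R^n$ and then against the density of $\kappa^\circ$:
\[
\E\,|J^T\nabla e_j(\la(v))|^2=\E\big[(je_j^2-e_jLe_j)(\la(v))\big]=\E\big[(je_j^2-e_jLe_j)(\kappa^\circ)\big]=\E\,|\nabla e_j(\kappa^\circ)|^2 .
\]
The last quantity is $\E\,|\nabla e_j(\la(v))|^2$. Hence the non-negative operator $\mathrm{Id}_H-JJ^T$ almost surely annihilates $\nabla e_2$, $\nabla e_3$ and $\nabla e_4$. These vectors span $H$ at any point with distinct coordinates.
\end{proof}

\subsection{The Jordan algebra}
We recall the theorem of Jordan, von Neumann and Wigner \cite{JNW}. Consider a finite-dimensional commutative real algebra in which every element generates an associative subalgebra, and in which a sum of squares of non-zero elements is never zero. Such an algebra is a direct sum of simple Euclidean Jordan algebras. Its rank is the degree of the minimal polynomial of a generic element. The simple algebras of rank $4$ are those of the $4\times4$ real, complex and quaternionic Hermitian matrices. Their dimensions are $10$, $16$ and $28$.

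\begin{proof}[Proof of Theorem \ref{thm:five}]
Fix a realization of $\psi$ for which the conclusion of Lemma \ref{lem:submersion} holds. Let $V=\R^n\oplus\R u$ be an orthogonal sum with $|u|^2=4$, and extend $\psi$ to $V$ by $\psi(z;v+su)=\psi(z-s;v)$. Write $p_j(v)$ for $p_j(\la(v))$. These are polynomials on $V$, with $p_1(v)=\langle u,v\rangle$ and $p_2(v)=|v|^2$.

Call $v\in V$ \emph{regular} if its eigenvalues are distinct and the four vectors $c_i=\nabla\la_i(v)$ are orthonormal. By Lemma \ref{lem:submersion}, almost every $v$ is regular. Define a commutative product on $V$ by requiring that $\langle v\circ v',v''\rangle$ be the symmetric trilinear form associated with $p_3$. The gradients of $p_1,p_2,p_3$ at a regular point give
\begin{equation}\label{eq:frame}
u=\sum_ic_i,\qquad v=\sum_i\la_i(v)c_i,\qquad v\circ v=\sum_i\la_i(v)^2c_i .
\end{equation}
In particular, the polynomial identity $|v\circ v|^2=p_4(v)$ holds on all of $V$.

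Fix a regular $v$. We claim that $c_i\circ c_i=c_i$ and that $c_i\circ c_j=0$ for $i\neq j$. By (H1), the function $\la_1+\cdots+\la_j$ lies above its differential at $v$:
\[
\la_1(w)+\cdots+\la_j(w)\geq\langle c_1+\cdots+c_j,w\rangle\qquad(w\in V),
\]
with equality for $j=4$. Take $w=\sum_i\mu_ic_i$ with $\mu_1\geq\cdots\geq\mu_4$. These inequalities say that $\la(w)$ majorizes $\mu$. Since $|\la(w)|=|w|=|\mu|$, the strict convexity of the square forces $\la(w)=\mu$.

Thus $p_j(\sum_i\mu_ic_i)=\sum_i\mu_i^j$ on an open set of vectors $\mu$, and hence for all $\mu\in\R^4$. For $w=\sum_i\mu_ic_i$, the cases $j=3$ and $j=4$ give
\[
\langle w\circ w,c_i\rangle=\mu_i^2,\qquad |w\circ w|^2=\sum_i\mu_i^4 .
\]
This is the equality case of Bessel's inequality. Hence $w\circ w=\sum_i\mu_i^2c_i$, which proves the claim.

By \eqref{eq:frame}, each regular element lies in an associative subalgebra with unit $u$, and its minimal polynomial is $\psi(\,\cdot\,;v)$. By density, $u$ is the unit of $V$ and every element generates an associative subalgebra. Moreover $\langle v\circ v,u\rangle=|v|^2$, so a sum of squares of non-zero elements is not zero. Hence $V$ is a Euclidean Jordan algebra of rank $4$. Its eigenvalues are the $\la_i$, and its trace form is the scalar product of $V$.

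Suppose that $V$ is not simple. It is then the orthogonal sum of two non-zero ideals, and the two components of a standard Gaussian vector of $V$ are independent. The largest eigenvalue of the first component is the sum of a non-degenerate Gaussian variable, which comes from the unit of that ideal, and of an independent variable. Its difference with the largest eigenvalue of the second component therefore has a continuous positive density. If $\omega$ denotes the smallest gap between the eigenvalues of the Gaussian vector, we get
\[
\liminf_{\eps\to0}\ \eps^{-1}\,\mathbb P(\omega<\eps\mid\psi)>0 .
\]
On the other hand, by the third assertion of Proposition \ref{prop:limit}, $\mathbb P(\omega<\eps)=O(\eps^{1+\beta})$. By Fatou's lemma, $V$ is almost surely simple.

Its dimension $n+1=4+6\beta$ is therefore $10$, $16$ or $28$, so that $\beta\in\{1,2,4\}$.
\end{proof}

\begin{remark}
For integer $\beta$, the proof uses compactness and gives no explicit bound on the size. We have not decided whether, for a fixed $N\geq4$, there are associative models with a large finite parameter. By Theorem \ref{thm:unitary}, they cannot be unitary models.
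\end{remark}

\begin{remark}
Our results do not contradict the positivity conjecture for $\beta$-addition. That conjecture asks for one probability measure $a\star b$ for each pair $(a,b)$. A model provides all these measures at once, from a single random relative position of two bases which does not depend on $a$ and $b$. It is this relative position which, in large sizes, exists only for $\beta\in\{0,1,2,4,+\infty\}$.
\end{remark}

\end{document}
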